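\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LV}{\mathcal{L}_V}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Pb}{\mathbb{P}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Strichartz estimates without loss on compact tori]{Strichartz estimates without loss for Schr\"odinger operators on compact tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\LV=\Delta+V$ on the torus $\T^n$, $n=1,2$. Here every geodesic is trapped, and for $V=0$ the mass-critical Strichartz estimate is false. We prove that it holds on unit time intervals with no loss, almost surely, when $V$ is a fractional Gaussian noise in one variable that is rougher than white noise. It fails for every potential in $H^s$ with $s>-1/2$, so the regularity exponent is optimal. We deduce the same estimate for divergence form operators with $C^{1,\alpha}$ coefficients, $\alpha<1/2$, and well-posedness in $L^2$ of the mass-critical nonlinear equation. To our knowledge these are the first such examples on a compact manifold.
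\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much trapping the Strichartz estimates can tolerate. Let $X$ be a manifold of dimension $n$ with nonnegative Laplacian $\Delta$, and let $\LV=\Delta+V$ with $V$ real. The estimates in question are
\begin{equation}\label{S}
\|e^{it\LV}u_0\|_{L^q([0,1];L^r(X))}\leq C\|u_0\|_{L^2(X)}
\end{equation}
for \emph{admissible} pairs
\begin{equation}\label{adm}
2\leq q,r\leq\infty,\qquad 2/q+n/r=n/2,\qquad (q,r,n)\neq(2,\infty,2).
\end{equation}
On nontrapping scattering manifolds they were proved by Hassell-Tao-Wunsch \cite{HTW}, and globally in time by Hassell-Zhang \cite{HZ}. Burq-Guillarmou-Hassell \cite{BGH} allowed a thin hyperbolic trapped set. Their theorem was made global by Bouclet-Mizutani \cite{BM} and extended to potentials by Zhang-Zheng \cite{ZZ}. On negatively curved surfaces the thinness has since been removed \cite{HSTZ,Z}. All these results depend on waves leaving the trapped set.

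On a closed manifold nothing leaves. Burq-G\'erard-Tzvetkov \cite{BGT} proved \eqref{S} with a loss of $1/q$ derivatives, and a loss is necessary on the sphere. Flat tori are the best case known. At the mass-critical exponent
\[
q=r=p:=2(n+2)/n
\]
an arbitrarily small loss suffices \cite{B93,BD}. It cannot be removed, as Bourgain \cite{B93} showed on $\T$ and Takaoka-Tzvetkov \cite{TT} on $\T^2$. Herr-Kwak \cite{HK1} found the exact logarithmic loss on $\T^2$, and proved in \cite{HK2} that the cubic flow is not uniformly continuous on any neighborhood of $0$ in $L^2$. Estimates without loss are known below the exponent $p$ \cite{DFGGL,Y} and on time intervals that shrink with the frequency \cite{HK1,Q}. For white noise potentials the published estimates also lose derivatives \cite{MZ}. We know of no second order elliptic operator on a compact manifold for which \eqref{S} has been proved with $q<\infty$. We construct such operators here.\vspace{0.2cm}

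Let $\T=\mathbb R/2\pi\Z$ and $X=\T^n$ with $n\in\{1,2\}$, so that $p=6$ or $p=4$. The coordinate is $x$ if $n=1$ and $(x,y)$ if $n=2$. A real $V\in H^s(X)$ with $s>-1$ is form bounded with relative bound zero, so $\LV$ is self-adjoint with form domain $H^1(X)$. For $\delta<1/2$ and $\kappa>0$ we set
\begin{equation}\label{noise}
V_{\delta,\kappa}(x)=\kappa\sum_{k\neq0}|k|^{\delta}g_ke^{ikx},
\end{equation}
where $g_1,g_2,\dots$ are independent standard complex Gaussians and $g_{-k}=\overline{g_k}$. This potential depends only on $x$. Almost surely it lies in $H^s$ and in $C^s$ for all $s<-\frac12-\delta$. The case $\delta=0$ is white noise on the circle.

Our main result is the following.

\begin{theorem}\label{thm}
Let $X=\T^n$ with $n\in\{1,2\}$, and let $\kappa>0$.

(i) If $0<\delta<1/2$ and $V=V_{\delta,\kappa}$, then almost surely \eqref{S} holds for all admissible pairs with $q\geq p$. In particular there is a finite $C=C(V)$ such that
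\begin{equation}\label{Sp}
\|e^{it\LV}u_0\|_{L^p([0,1]\times X)}\leq C\|u_0\|_{L^2(X)}\qquad\text{for all }u_0\in L^2(X).
\end{equation}

(ii) The estimate \eqref{Sp} fails almost surely for $V=V_{\delta,\kappa}$ with $\delta\leq0$. It also fails for every real $V\in H^s(X)$ with $s>-1/2$.
\end{theorem}

Thus $H^s(X)$ contains a potential satisfying \eqref{Sp} when $s<-1/2$, and none when $s>-1/2$. The potential can be exchanged for a variable coefficient. Write $P_a=-\partial_xa(x)\partial_x$ if $n=1$, and $P_a=-\partial_xa(x)\partial_x-\partial_y^2$ if $n=2$.

\begin{corollary}\label{cor}
For $0<\alpha<1/2$ there are coefficients $a$ arbitrarily close to $1$ in $C^{1,\alpha}(\T)$, with $\int_0^{2\pi}a^{-1/2}dx=2\pi$, such that $P_a$ satisfies \eqref{S} for all admissible pairs with $q\geq p$. For $\alpha>1/2$, no positive $a\in C^{1,\alpha}(\T)$ with this normalization has that property.
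\end{corollary}

\begin{remark}
The operator $P_a$ is the Laplacian of a flat torus with a weighted measure. It is not a Laplace-Beltrami operator. We do not settle whether a smooth closed Riemannian manifold can satisfy \eqref{S}. Our proof uses that $p$ is an even integer, and it does not cover $n\geq3$ or $q<p$.
\end{remark}

The second theorem treats the inhomogeneous and nonlinear equations.

\begin{theorem}\label{thm-in}
Let $\mathcal L$ be one of the operators in Theorem \ref{thm}(i) or in the first part of Corollary \ref{cor}.

(i) For admissible $(q,r)$, $(\tilde q,\tilde r)$ with $q,\tilde q\geq p$,
\begin{equation}\label{Sin}
\Big\|\int_0^te^{i(t-t')\mathcal L}F(t')\,dt'\Big\|_{L^q([0,1];L^r(X))}\leq C\|F\|_{L^{\tilde q'}([0,1];L^{\tilde r'}(X))}.
\end{equation}

(ii) The equation $i\partial_tu+\mathcal Lu=\pm|u|^{4/n}u$ is locally well-posed in $L^2(X)$. Solutions are unique in $C_tL^2\cap L^p_{t,z}$ and depend on the data in a locally Lipschitz way. Data of small $L^2$ norm give global solutions, and on a small ball the flow is Lipschitz on every bounded time interval.
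\end{theorem}

The loss on the square torus comes from the arithmetic of the squares. A rough potential couples $e^{ijx}$ with $e^{-ijx}$ and moves the eigenvalue $j^2$ by an independent random amount of size $j^\delta$. Each resonance of $p/2$ frequencies then has boundedly many solutions on average. Some have unboundedly many, and the data may be chosen after the potential. We deal with this in two ways. If the mass is spread over many values of $j$, we sample about $\log N$ frequencies from the data, which is few enough for a union bound. Otherwise we split an extremizer into two parts that interact weakly.

Removing a loss by randomizing frequencies goes back to Bourgain's solution of the $\Lambda(p)$ problem \cite{B89}; see \cite{TS} for randomized exponential sums. There each frequency is selected independently, while for $n=2$ we have only $N$ random variables for $N^2$ frequencies. The sampling is in the spirit of Maurey's empirical method, and the count of disjoint configurations is that of Erd\H os-Tetali \cite{ET}. Absorbing a best constant after a splitting is a familiar device, used in another form in \cite{Y}. Section 2 uses the standard Lyapunov-Schmidt reduction for Hill operators, as in \cite{DM}.\vspace{0.2cm}

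We fix some notation. Tori carry their Haar probability measure, $e_j=e^{ijx}$, and $\langle k\rangle=(1+|k|^2)^{1/2}$. We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of the frequency parameters and of the data.

Section 2 reduces $\LV$ to an explicit model. Section 3 proves Theorem \ref{thm}(i), and Section 4 proves Theorem \ref{thm}(ii). Corollary \ref{cor} and Theorem \ref{thm-in} are proved in Section 5. The appendix records the lattice point bound that we need.

\section{Preliminaries: reduction to a model operator}

In this section $V(x)=\sum v_ke^{ikx}$ is real and satisfies
\begin{equation}\label{A}
|v_k|\lesssim\langle k\rangle^\theta\qquad\text{for some }0\leq\theta<1/2.
\end{equation}
The potentials \eqref{noise} do so almost surely, since $|g_k|\lesssim\sqrt{\log(2|k|)}$. Let $h=-\partial_x^2+V$ on $L^2(\T)$, with domain $D(h)=\{f\in H^1:-f''+Vf\in L^2\}$.

For $j\geq1$ write $v_{2j}=|v_{2j}|\zeta_j$ with $|\zeta_j|=1$, and put $\omega_j=\lfloor|v_{2j}|\rfloor$. Define a self-adjoint operator $h_0$ by $h_0e_0=0$ and
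\begin{equation}\label{h0}
h_0(\zeta_je_j\pm e_{-j})=(j^2\pm\omega_j)(\zeta_je_j\pm e_{-j}),\qquad j\geq1.
\end{equation}
Then for all $j\neq0$ we have $h_0e_j=j^2e_j+w_je_{-j}$ with $|w_j-v_{-2j}|\leq1$.

\begin{lemma}\label{conj}
There is an operator $T$, bounded and invertible on $L^2(\T)$ and on $L^p(\T)$, such that $T^{-1}hT-h_0$ is bounded on $L^2(\T)$.
\end{lemma}

\begin{proof}
We will use the elementary bound
\begin{equation}\label{schur}
\sum_{l\neq\pm j}\frac{(|j|+|l|)^{2\theta-1}}{\big||j|-|l|\big|}\lesssim\langle j\rangle^{2\theta-1}\log(2+|j|).
\end{equation}
For $j\neq0$ let $\|f\|_{(j)}=\sum_l(1+|l|/|j|)^\theta|\hat f(l)|$. By \eqref{A},
\begin{equation}\label{Vf}
|\widehat{Vf}(l)|\lesssim(|j|+|l|)^\theta\|f\|_{(j)}.
\end{equation}
Define $S_j$ by $\widehat{S_jf}(l)=\widehat{Vf}(l)/(j^2-l^2)$ for $l\neq\pm j$, and $\widehat{S_jf}(\pm j)=0$. By \eqref{schur} and \eqref{Vf}, its norm for $\|\cdot\|_{(j)}$ is $O(|j|^{\theta-1}\log(2|j|))$. So for $|j|\geq j_0$, with $j_0$ large, we may set $\phi_j=(1-S_j)^{-1}e_j=e_j+\psi_j$. Since $\psi_j=S_j\phi_j$, we have $\hat\psi_j(\pm j)=0$ and
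\begin{equation}\label{psi}
\|\psi_j\|_\infty\leq\|\psi_j\|_{(j)}\lesssim|j|^{\theta-1}\log|j|,\qquad
|\hat\psi_j(l)|\lesssim\frac{(|j|+|l|)^{\theta-1}}{\big||j|-|l|\big|}.
\end{equation}
In particular $\phi_j\in H^1$. The Fourier coefficients of $(-\partial_x^2+V-j^2)\phi_j$ vanish for $l\neq\pm j$, and $\widehat{V\psi_j}(\pm j)=O(1)$ by \eqref{Vf} and \eqref{psi}. Hence $\phi_j\in D(h)$ and
\begin{equation}\label{hphi}
h\phi_j=j^2\phi_j+w_je_{-j}+O(1)e_j+O(1)e_{-j},
\end{equation}
where the $O(1)$ terms are scalars.

For $|j|<j_0$ choose $\phi_j=e_j+\psi_j\in D(h)$ with $\psi_j$ small in $H^1$. This is possible because $D(h)$ is a form core. Since $\theta<1/2$, we can arrange $\sum_j\|\psi_j\|_\infty^2\leq1/4$. Define $Te_j=\phi_j$. Then $\|T-1\|_{L^2\to L^\infty}\leq1/2$, so $T$ is invertible on $L^2$ and on $L^p$.

Let $R=hT-Th_0$ on trigonometric polynomials. By \eqref{hphi},
\[
Re_j=O(1)e_j+O(1)e_{-j}-w_j\psi_{-j},\qquad|j|\geq j_0.
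\]
By \eqref{psi}, the $l$-th coefficient of the last term is at most a constant times the summand in \eqref{schur}. Schur's test shows that $R$ is bounded on $L^2$. Trigonometric polynomials are a core for $h_0+T^{-1}R$, so $T^{-1}hT$ extends that operator. The two have a common point in their resolvent sets, hence they are equal.
\end{proof}

Let $H_0=h_0$ if $n=1$, and $H_0=h_0-\partial_y^2$ if $n=2$. Its eigenvalues are integers.

\begin{proposition}\label{equiv}
Under \eqref{A}, the estimate \eqref{Sp} holds if and only if
\begin{equation}\label{S0}
\|e^{itH_0}u_0\|_{L^p(\T\times X)}\lesssim\|u_0\|_{L^2(X)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $T$ act in the variable $x$. It is invertible on $L^2(X)$ and $L^p(X)$. The group $U(t)=T^{-1}e^{it\LV}T$ is generated by $i(H_0+R')$, with $R'$ bounded on $L^2(X)$. Therefore
\[
U(t)-e^{itH_0}=i\int_0^te^{i(t-t')H_0}R'U(t')\,dt'=i\int_0^tU(t-t')R'e^{it'H_0}\,dt'.
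\]
By Minkowski's inequality, one group satisfies the estimate on $[0,1]$ exactly when the other does. By unitarity, the intervals $[0,1]$ and $[0,2\pi]$ are equivalent for $H_0$.
\end{proof}

\section{Strichartz estimate for the Schr\"odinger equation with $\LV$}

We prove Theorem \ref{thm}(i) in this section. Below, $m$ ranges over $\Z$ if $n=2$, and $m=0$ if $n=1$.

\begin{proposition}\label{model}
Let $0<\delta<1/2$. Let $\lambda_j$, $j\geq1$, be independent integer-valued random variables with
\begin{equation}\label{law}
\Pb(\lambda_j=j^2+b)\lesssim j^{-\delta}e^{-|b|/j^\delta},\qquad b\in\Z.
\end{equation}
Put $\chi_{j,m}=e^{i(jx+my+t(\lambda_j+m^2))}$. Almost surely there is a finite $C$ such that, for all finitely supported $c$,
\begin{equation}\label{Lp}
\Big\|\sum_{j,m}c_{j,m}\chi_{j,m}\Big\|_{L^p(\T\times X)}\leq C\|c\|_{\ell^2}.
\end{equation}
\end{proposition}

We call $j$ the \emph{column} of the frequency $(j,m)$. For a sum $u$ as in \eqref{Lp}, let $u_j$ be its part in column $j$, and let $u_B=\sum_{j\in B}u_j$. Norms in this section are taken over $\T\times X$. The numbers $m+m'$ and $m^2+m'^2$ determine $\{m,m'\}$, so in both dimensions
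\begin{equation}\label{col}
\|u_j\|_p\leq2\|u_j\|_2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm}(i), assuming Proposition \ref{model}]
The variable $|g_{2j}|$ has density $2\rho e^{-\rho^2}$. Hence both sequences $\lambda_j=j^2\pm\omega_j$ satisfy \eqref{law}. Expand $u_0$ in the eigenfunctions of $H_0$. By \eqref{h0}, $e^{itH_0}u_0$ consists of the column $j=0$, which obeys \eqref{col}, and four sums of the form \eqref{Lp}, two of them with $x$ replaced by $-x$. This proves \eqref{S0}, and hence \eqref{Sp}. Interpolation with the conservation of the $L^2$ norm gives the other pairs.
\end{proof}

The rest of the section proves Proposition \ref{model}. We first work on one block of frequencies. Let $N$ be a large power of $2$, and set
\[
\nu=p/2\in\{2,3\},\qquad J=N^\delta,\qquad L=\lceil\log N\rceil,\qquad\Omega=[N,2N)\cap\Z.
\]
Let $\Xi$ be the set of frequencies $(j,m)$ with $j\in\Omega$ and $0\leq m<N$. By \eqref{law}, with probability $1-O(N^{-1})$,
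\begin{equation}\label{G0}
|\lambda_j-j^2|\leq N\qquad\text{for all }j\in\Omega.
\end{equation}

A \emph{label} is an integer triple $\ell=(k,k',E)$ with $0\leq k\leq6N$, $0\leq k'\leq2N$ and $0\leq E\leq15N^2$. There are at most $N^5$ labels. When \eqref{G0} holds, every product $\chi_{\xi_1}\cdots\chi_{\xi_\nu}$ with $\xi_i\in\Xi$ equals $e^{i(kx+k'y+Et)}$ for a label, which we denote by $\ell(\xi_1,\dots,\xi_\nu)$.

An \emph{edge} is a subset of $\Omega$ with $\nu$ elements. The \emph{cell} $\cC_\ell$ consists of the edges $e$ with $\sum_{j\in e}j=k$ and
\begin{align*}
&\textstyle\sum_{j\in e}\lambda_j=E&&\text{if }n=1,\\
&\textstyle 2E-k'^2-2\sum_{j\in e}\lambda_j=D^2\ \text{ for some integer }D\geq0&&\text{if }n=2.
\end{align*}
If $(\xi_1,\dots,\xi_\nu)$ has distinct columns and label $\ell$, then its columns form an edge of $\cC_\ell$; for $n=2$ take $D=|m_1-m_2|$. Each edge of $\cC_\ell$ arises from at most six such tuples. The event $e\in\cC_\ell$ depends only on the $\lambda_j$ with $j\in e$. We say that a set $B\subset\Omega$ \emph{cuts} $e$ if $e$ meets both $B$ and its complement.

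\begin{lemma}\label{prob}
For every label $\ell$ and every $B\subset\Omega$,
\begin{gather}
\sum_e\Pb(e\in\cC_\ell)\lesssim1,\label{Pa}\\
\sum_{e\text{ cut by }B}\Pb\big(e\in\cC_\ell\,\big|\,\lambda_j,\ j\in B\big)\lesssim|B|^2J^{-1/2}.\label{Pb}
\end{gather}
\end{lemma}

\begin{proof}
Let $b$ denote a sum of $\lambda_j-j^2$ over one, two or three distinct columns in $\Omega$. By \eqref{law}, $\Pb(b=w)\lesssim J^{-1}e^{-|w|/(4J)}$. Suppose that in a family of events of the form $\{b=w\}$, at most $M_i$ have $w\in[iJ,(i+1)J)$. Then the sum of their probabilities is
\begin{equation}\label{star}
\lesssim J^{-1}\sum_{i\in\Z}e^{-|i|/4}M_i.
\end{equation}

For \eqref{Pa}, take $b$ to be the sum over $e$. If $n=2$ and $e=\{j_1,j_2\}$, the condition is
\[
(j_1-j_2)^2+D^2=2E-k'^2-k^2-2b.
\]
If $n=1$, let $e=\{j_1,j_2,j_3\}$, $d=j_1-j_2$ and $d'=j_2-j_3$. The condition is
\[
2(d^2+dd'+d'^2)=3E-k^2-3b.
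\]
In both cases Lemma \ref{lattice} gives $M_i\lesssim J$ for $|i|\leq N$. For $|i|>N$ the trivial bound $M_i\lesssim N^2+|i|J$ suffices. Now apply \eqref{star}.

For \eqref{Pb}, fix $e\cap B$, which can be done in at most $2|B|^2$ ways. Take $b$ to be the sum over $e\setminus B$. If $e\setminus B$ is a single column, that column is determined by $k$. The condition then fixes $b$ when $n=1$, and fixes $D^2+2b$ when $n=2$. If $e\setminus B=\{j,j'\}$, then $n=1$, and the condition fixes $j+j'$ and $(j-j')^2+2b$. An interval of length $2J$ contains $O(J^{1/2})$ squares. So $M_i\lesssim J^{1/2}$ in every case.
\end{proof}

The next two lemmas contain all that we use about the randomness. Put $\gamma=\lceil28/\delta\rceil$ and $K=2\gamma^2$.

\begin{lemma}\label{closure}
With probability $1-O(N^{-1})$, every $B_0\subset\Omega$ with $|B_0|\leq L^9$ is contained in a set $B\subset\Omega$ that has $|B|\leq K|B_0|$ and cuts at most $K$ edges of each cell.
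\end{lemma}

\begin{proof}
A \emph{step} from $B$ consists of a label $\ell$ and edges $e^1,\dots,e^\gamma\in\cC_\ell$, all cut by $B$, such that the sets $e^i\setminus B$ are pairwise disjoint. The step leads to $B\cup e^1\cup\dots\cup e^\gamma$, so it adds at most $2\gamma$ columns.

Condition on the $\lambda_j$ with $j\in B$. The $\gamma$ events $e^i\in\cC_\ell$ are then independent. If $|B|\leq L^{10}$, \eqref{Pb} shows that the conditional expected number of steps from $B$ is at most
\[
N^5\big(CL^{20}J^{-1/2}\big)^\gamma\leq N^{5-\gamma\delta/4}\leq N^{-2}.
\]
Whether a given sequence of steps occurs depends only on the $\lambda_j$ in the set that it reaches. We may therefore iterate this bound. For $1\leq\tau\leq L^9$, the expected number of sequences of $\tau$ consecutive steps, starting from any set of $\tau$ columns, is at most $N^\tau N^{-2\tau}$. With probability $1-O(N^{-1})$ there is no such sequence for any of these $\tau$. We assume this from now on.

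Distinct edges of one cell through a column $j$ have no other common column, since they have the same sum. There is no step from $\{j\}$. So each column lies in fewer than $\gamma$ edges of any cell.

Given a nonempty $B_0$, take steps as long as possible. After fewer than $|B_0|$ steps we reach a set $B$ from which there is no step, and $|B|\leq(2\gamma+1)|B_0|$. Fix a cell, and take a maximal family of its edges that are cut by $B$ and are disjoint outside $B$. This family covers fewer than $2\gamma$ columns outside $B$. Every cut edge of the cell contains one of these columns. Hence fewer than $2\gamma^2$ edges are cut. For empty $B_0$, take $B$ empty.
\end{proof}

\begin{lemma}\label{sample}
With probability $1-O(N^{-1})$, for all $\xi_1,\dots,\xi_L\in\Xi$, the set
\[
G=\bigcup_{i_1<\dots<i_\nu}\cC_{\ell(\xi_{i_1},\dots,\xi_{i_\nu})}
\]
has at most $CL^\nu$ edges, where $C$ is deterministic and independent of $N$.
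\end{lemma}

\begin{proof}
The labels that occur are determined by the $L$ triples $(j_i,m_i,\lambda_{j_i})$. When \eqref{G0} holds, they therefore form one of a deterministic list of at most $(3N^3)^L\leq N^{4L}$ families. Fix one family from this list, and let $G$ be the union of its cells.

By \eqref{Pa}, $\sum_e\Pb(e\in G)\leq C_1L^\nu$ with $C_1\geq1$. Let $M=\lceil8C_1L^\nu\rceil$. Disjoint edges belong to $G$ independently. So the probability that $G$ contains $M$ pairwise disjoint edges is at most
\[
(C_1L^\nu)^M/M!\leq\exp(-M)\leq N^{-7L}.
\]

Call a pair of distinct intersecting edges of $G$ a \emph{fork}. In a fork, either edge is cut by the other. By \eqref{Pa} and \eqref{Pb}, the expected number of forks is $O(L^{2\nu}J^{-1/2})$, which is at most $N^{-\delta/4}$. Forks on disjoint sets of columns occur independently. So the probability of $\gamma L$ disjoint forks is at most $N^{-\gamma\delta L/4}\leq N^{-7L}$.

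By the union bound, we may assume that neither event occurs for any family in the list. We may also assume \eqref{G0} and the conclusion of Lemma \ref{closure}. Let $B_0$ be the set of columns of a maximal collection of disjoint forks, so that $|B_0|\leq5\gamma L$. Let $B$ be given by Lemma \ref{closure}. At most $|B|^\nu\lesssim L^\nu$ edges lie inside $B$. At most $KL^\nu$ edges of $G$ are cut by $B$. The remaining edges of $G$ avoid $B_0$, so by maximality they are pairwise disjoint, and there are fewer than $M$ of them.
\end{proof}

We now fix a realization for which \eqref{G0} and both lemmas hold. By a \emph{wave} we mean a sum $u=\sum_{\xi\in\Xi}c_\xi\chi_\xi$.

\begin{lemma}\label{multi}
(i) Every wave satisfies
\begin{equation}\label{light}
\|u\|_p^p\lesssim\|u\|_2^{p-2}\Big(\|u\|_2^2+L^9\max_j\|u_j\|_2^2\Big).
\end{equation}

(ii) Suppose that $B$ cuts at most $K$ edges of each cell. Let $f=u_B$ and $g=u_{\Omega\setminus B}$. Then
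\begin{equation}\label{cut}
\|f^ig^{\nu-i}\|_2\lesssim\|u\|_2^\nu,\qquad0<i<\nu.
\end{equation}
\end{lemma}

\begin{proof}
Expand a product $f_1\cdots f_\nu$ of waves with coefficients $c^1,\dots,c^\nu$. The terms with a repeated column have total $L^2$ norm $O(\prod\|f_i\|_2)$. For $n=2$ this holds because at most two of them share a label. For $n=1$, inclusion-exclusion writes their sum as a combination of $\sum c^1_jc^2_jc^3_j\chi_{j,0}^3$ and three products like $(\sum c^1_jc^2_j\chi_{j,0}^2)f_3$. The first factor in that product is bounded pointwise by $\|f_1\|_2\|f_2\|_2$.

To the other terms we apply Plancherel's theorem, and then the Cauchy-Schwarz inequality for each label. This gives
\begin{equation}\label{CS}
\|f_1\cdots f_\nu\|_2^2\lesssim\prod_i\|f_i\|_2^2+\sum_{\xi_1,\dots,\xi_\nu}\mathcal N\big(\ell(\xi_1,\dots,\xi_\nu)\big)\prod_i|c^i_{\xi_i}|^2,
\end{equation}
where $\mathcal N(\ell)$ counts the edges of $\cC_\ell$ that occur in the expansion. In (ii) only edges cut by $B$ occur, so $\mathcal N\leq K$, and \eqref{cut} follows.

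For (i), normalize $\|u\|_2=1$ and let $\mu_*=\max_j\|u_j\|_2^2$. Draw $\xi_1,\dots,\xi_L$ independently from the distribution $|c_\xi|^2$ on $\Xi$. Write $\mathbf E$ for the expectation in this sample only. By \eqref{CS},
\[
\|u\|_p^p\lesssim1+\mathbf E\,|\cC_{\ell(\xi_1,\dots,\xi_\nu)}|.
\]
Consider the column sums $j_{i_1}+\dots+j_{i_\nu}$ for $i_1<\dots<i_\nu$. Two given sums agree with probability at most $\mu_*$, because some index appears in only one of them. So, except with probability at most $L^{2\nu}\mu_*$, all these sums are distinct. In that case the corresponding cells are disjoint, and Lemma \ref{sample} bounds the sum of their sizes by $CL^\nu$. In any case it bounds that sum by $CL^{2\nu}$. Hence
\[
\binom L\nu\mathbf E\,|\cC_{\ell(\xi_1,\dots,\xi_\nu)}|\leq CL^\nu\big(1+L^{3\nu}\mu_*\big).
\]
Since $\nu\leq3$, this proves \eqref{light}.
\end{proof}

\begin{lemma}\label{block}
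Every wave satisfies $\|u\|_p\leq C\|u\|_2$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
The space of waves has finite dimension. Let $\Lambda$ be the best constant, attained at $u$ with $\|u\|_2=1$. Put $\mu(B)=\|u_B\|_2^2$ and $\eta=1/(4K)$. Let $S$ consist of the $L^9$ columns of largest mass $\mu$. We distinguish three cases.

Suppose first that $\mu(S)\leq\eta$. Columns outside $S$ have mass at most $L^{-9}$, so $\|u_{\Omega\setminus S}\|_p\lesssim1$ by \eqref{light}. Thus $\Lambda\leq\sqrt\eta\,\Lambda+C$.

Suppose next that one column has mass greater than $\eta$. Applying \eqref{col} to that column gives $\Lambda\leq2+\sqrt{1-\eta}\,\Lambda$.

In the remaining case there is $\tau\leq L^9$ such that the set $B_0$ of the $\tau$ heaviest columns has $\eta<\mu(B_0)\leq2\eta$. Let $B$ be given by Lemma \ref{closure}. It is a union of $K$ sets of at most $\tau$ columns, and none of these is heavier than $B_0$. Therefore
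\[
\eta<\mu(B)\leq K\mu(B_0)\leq1/2.
\]
Let $f=u_B$ and $g=u_{\Omega\setminus B}$. By \eqref{cut} and the binomial formula,
\[
\Lambda^\nu=\big\||u|^\nu\big\|_2\leq\big\||f|^\nu+|g|^\nu\big\|_2+C.
\]
Again by \eqref{cut}, $\int|fg|^\nu\leq\|f^{\nu-1}g\|_2\|fg^{\nu-1}\|_2\lesssim1$. It follows that
\[
\big\||f|^\nu+|g|^\nu\big\|_2^2\leq\Lambda^p\big(\mu(B)^\nu+(1-\mu(B))^\nu\big)+C\leq(1-\eta)\Lambda^p+C.
\]
Thus $\Lambda^\nu\leq\sqrt{1-\eta}\,\Lambda^\nu+C$.

In all three cases $\Lambda$ is bounded independently of $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
By the Borel-Cantelli lemma, almost surely \eqref{G0} and Lemma \ref{block} hold for all large dyadic $N$.

For $n=2$ we must remove the restriction on $m$, which we do by the C\'ordoba-Fefferman argument. Let $u$ have columns in $\Omega$, and let $u^I$ be its part with $IN\leq m<(I+1)N$. The Galilean substitution $y\mapsto y+2INt$ turns $|u^I|$ into the modulus of a wave. Hence $\|u^I\|_4\lesssim\|u^I\|_2$.

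A term $\chi_{\xi_1}\overline{\chi_{\xi_2}}\chi_{\xi_3}\overline{\chi_{\xi_4}}$ contributes to $\int|u|^4$ only if $m_1+m_3=m_2+m_4$ and
\[
2|m_1-m_2||m_1-m_4|=|\lambda_{j_1}-\lambda_{j_2}+\lambda_{j_3}-\lambda_{j_4}|\leq10N^2.
\]
So $m_2$ and $m_4$ lie within $3N$ of $m_1$ and $m_3$, in some order. H\"older's inequality now gives
\[
\|u\|_4^2\lesssim\sum_I\|u^I\|_4^2\lesssim\|u\|_2^2.
\]

For each of the finitely many remaining $N$, \eqref{col} gives $\|u_\Omega\|_p\leq2\sqrt N\|u_\Omega\|_2$. Finally, the Littlewood-Paley inequality in $x$ and Minkowski's inequality give $\|u\|_p^2\lesssim\sum_N\|u_{[N,2N)}\|_p^2$. This proves \eqref{Lp}.
\end{proof}

\section{Failure of the estimate for more regular potentials}

We now prove Theorem \ref{thm}(ii). We start from the failure of \eqref{Sp} for $V=0$, proved in \cite{B93} for $n=1$ and in \cite{TT} for $n=2$. It says that for every $\Gamma$ there is a trigonometric polynomial $f$ with
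\begin{equation}\label{flat}
\|e^{it\Delta}f\|_{L^p([0,1]\times X)}>\Gamma\|f\|_2.
\end{equation}
By Galilean invariance, both norms are unchanged when the spectrum of $f$ is translated in $\Z^n$.

First let $V=V(x)$ satisfy \eqref{A}, and suppose that $|v_{2j}|<1$ on arbitrarily long intervals of integers $j\geq1$. On these columns $\omega_j=0$, so $H_0=\Delta$ there. Translating the spectrum of $f$ into such an interval contradicts \eqref{S0}. By Proposition \ref{equiv}, \eqref{Sp} fails.

This applies almost surely to $V_{\delta,\kappa}$ with $\delta\leq0$. Indeed, the events $|v_{2j}|<1$ are independent and their probabilities are bounded below. It also applies to $V\in H^s(\T)$ with $-1/2<s<0$. Then \eqref{A} holds with $\theta=-s$, and $\sum_{|k|\leq N}|v_k|^2=o(N)$, so the $j$ with $|v_{2j}|\geq1$ have density zero.

It remains to treat a general $V\in H^s(\T^2)$, and we may assume $-1/2<s<0$ and $\hat V(0)=0$. Write $e_\xi$ for the character with frequency $\xi\in\Z^2$.

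\begin{lemma}\label{quasi}
For every $\epsilon>0$, all but $o(N^2)$ of the frequencies $|\xi|\leq N$ satisfy
\begin{equation}\label{close}
\sup_{0\leq t\leq1}\|e^{it\LV}e_\xi-e^{it\Delta}e_\xi\|_2\leq\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
Let $E=|\xi|^2$, $G=\langle\Delta-E\rangle^{-1/2}$ and $K_E=GVG$. Then $G(\LV-E-i)G$ is the sum of a unitary operator and $K_E$. If $\|K_E\|\leq1/2$, it follows that
\[
\|(\LV-E-i)^{-1}-(\Delta-E-i)^{-1}\|\leq2\|K_E\|.
\]
So $\phi=-i(\LV-E-i)^{-1}e_\xi$ satisfies $\|\phi-e_\xi\|_2\leq2\|K_E\|$ and $(\LV-E)\phi=i(\phi-e_\xi)$. The left side of \eqref{close} is therefore at most $6\|K_E\|$. It suffices to show that the following average of Hilbert-Schmidt norms tends to zero:
\begin{equation}\label{HS}
N^{-2}\sum_{|\xi|\leq N}\|K_{|\xi|^2}\|_{HS}^2=\sum_{k\neq0}|\hat V(k)|^2\Sigma_N(k),
\end{equation}
where
\[
\Sigma_N(k)=N^{-2}\sum_{|\xi|\leq N}\sum_{l\in\Z^2}\big\langle|l|^2-|\xi|^2\big\rangle^{-1}\big\langle|l+k|^2-|\xi|^2\big\rangle^{-1}.
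\]
We claim that $\Sigma_N(k)\lesssim(N+|k|)^{-1+\beta}$ for every $\beta>0$. We use that an integer $E$ has $O(\langle E\rangle^{\beta/4})$ representations as a sum of two squares.

Let $0<|k|\leq10N$. The terms with $|l|\geq20N$ contribute $O(N^{-2})$. For $|l|<20N$, summing over the values of $|\xi|^2$ gives
\[
\lesssim N^{\beta/2}\log N\,\big\langle2l\cdot k+|k|^2\big\rangle^{-1}.
\]
The integers $2l\cdot k+|k|^2$ are distinct along each line parallel to a coordinate axis for which $k_i\neq0$. So the last factor sums to $O(N\log N)$, and the claim follows.

Let $|k|>10N$. By symmetry we may assume $|l+k|\geq|l|$, and then the second factor is $O((|k|+|l|)^{-2})$. For each $\xi$ the sum over $l$ is thus $O(|k|^{-2+\beta})$. This proves the claim.

Taking $\beta<1+2s$, dominated convergence shows that \eqref{HS} tends to zero.
\end{proof}

Suppose that \eqref{Sp} holds with constant $\Gamma$, and take $f$ as in \eqref{flat}. By Lemma \ref{quasi}, for every $\epsilon$ we can translate the spectrum of $f$ so that all its frequencies satisfy \eqref{close}. Let $w=e^{it\Delta}f$ and $\tilde w=e^{it\LV}f$ on $[0,1]\times X$. Then $\|w-\tilde w\|_2\leq\epsilon\|\hat f\|_{\ell^1}$ and $|w|\leq\|\hat f\|_{\ell^1}$. Consequently
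\[
\|w\|_4^4\leq\|\tilde w\|_4\|w\|_4^3+\epsilon\|\hat f\|_{\ell^1}^4\leq\Gamma\|f\|_2\|w\|_4^3+\epsilon\|\hat f\|_{\ell^1}^4.
\]
The norm $\|w\|_4$ does not depend on the translation. Letting $\epsilon\to0$ contradicts \eqref{flat}. This completes the proof of Theorem \ref{thm}.

\section{Variable coefficients and the inhomogeneous Strichartz estimate}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $0<\delta<\frac12-\alpha$. Fix a realization for which Theorem \ref{thm}(i) holds along a sequence $\kappa\to0$, and for which the mean zero primitive $W$ of $V_{\delta,1}$ lies in $C^\alpha$. For small $\kappa$, a contraction argument in $C^\alpha(\T)$ solves
\[
w=\kappa W-\partial_x^{-1}(w^2-E_0),\qquad E_0=\int_\T w^2,
\]
with $w$ of mean zero and $\|w\|_{C^\alpha}\lesssim\kappa$. Thus $w'+w^2=V+E_0$, where $V=V_{\delta,\kappa}$.

Let $\phi>0$ satisfy $\phi'=w\phi$ and $\int_\T\phi^2=1$. Then $\phi\to1$ in $C^{1,\alpha}$ as $\kappa\to0$, and
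\[
\int_\T|f'|^2+(V+E_0)|f|^2=\int_\T|f'-wf|^2=\int_\T\phi^2|(f/\phi)'|^2.
\]
Introduce the coordinate $\tilde x=\int_0^x\phi^2$ on $\T$, and put $F(\tilde x)=f(x)/\phi(x)$ and $a(\tilde x)=\phi(x)^4$. The map $f\mapsto F$ is unitary on $L^2$ and is an isomorphism of every $L^r$. It carries the form above to $\int a|F'|^2$, so it conjugates $\LV+E_0$ to $P_a$. Also $a^{-1/2}d\tilde x=dx$, which gives the normalization. This proves the first statement.

Conversely, let $a\in C^{1,\alpha}$ be positive and normalized, with $\alpha>1/2$. The inverse substitution conjugates $P_a$ to $\LV$ with $V=w'+w^2$ and $w\in C^\alpha$. This $V$ lies in $H^s$ for some $s>-1/2$, and Theorem \ref{thm}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-in}]
Composing \eqref{S} with its dual gives \eqref{Sin} with $\int_0^1$ in place of $\int_0^t$. Since $q>\tilde q'$, the Christ-Kiselev lemma \cite{CK} gives \eqref{Sin}.

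For (ii), note that $4/n=p-2$, so
\[
\big\||u|^{p-2}u-|v|^{p-2}v\big\|_{p'}\lesssim\big(\|u\|_p+\|v\|_p\big)^{p-2}\|u-v\|_p.
\]
Let $I=[0,t_0]\subset[0,1]$ be an interval on which $\|e^{it\mathcal L}u_0\|_{L^p(I\times X)}$ is small. By \eqref{Sin}, the Duhamel map is a contraction on a small ball of $L^p(I\times X)$. Such an interval exists for every $u_0\in L^2$ by \eqref{Sp}, and it also serves for nearby data. The same estimates give continuity in $L^2$, Lipschitz dependence, and uniqueness after subdividing $I$.

If $i\partial_tu+\mathcal Lu=F$, then
\[
\|u(t)\|_2^2-\|u_0\|_2^2=2\,\mathrm{Im}\int_0^t\!\!\int_XF\bar u.
\]
This holds for $F\in L^1_tL^2$, and by density for $F\in L^{p'}$. Hence the nonlinear flow conserves the $L^2$ norm. For small data we may take $I=[0,1]$ and iterate. Negative times are treated in the same way.
\end{proof}

\section{Appendix: lattice points in thin annuli}

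We use the following case of the theorem of Shiu \cite[Theorem 1]{Sh}.

\begin{theorem}\label{shiu}
Let $f\geq0$ be multiplicative. Assume that $f(\varpi^l)\leq A^l$ for all prime powers $\varpi^l$, and that $f(m)\leq A_\epsilon m^\epsilon$ for every $\epsilon>0$. Let $0<\beta<1/2$. Then for large $x$ and $x^\beta<y\leq x$,
\[
\sum_{x-y<m\leq x}f(m)\leq C\frac y{\log x}\exp\Big(\sum_{\varpi\leq x}\frac{f(\varpi)}{\varpi}\Big),
\]
where $\varpi$ runs over primes and $C$ is independent of $x$ and $y$.
\end{theorem}

\begin{lemma}\label{lattice}
Let $Q(d,d')$ be $d^2+d'^2$ or $d^2+dd'+d'^2$. Let $0<\delta<1$ and $J=N^\delta$. For every interval $I\subset(-\infty,N^3]$ of length at most $3J$, the number of $(d,d')\in\Z^2$ with $Q(d,d')\in I$ is $O_\delta(J)$.
\end{lemma}

\begin{proof}
Let $x$ be the right endpoint of $I$. If $x\leq6J$, count all lattice points with $Q\leq6J$.

Otherwise, recall that $Q$ represents an integer $m\geq1$ exactly $4f(m)$ or $6f(m)$ times. Here $f(m)=\sum_{l|m}\chi(l)$, and $\chi$ is the nontrivial character modulo $4$ or $3$, respectively. The function $f$ is nonnegative, multiplicative and bounded by the divisor function. Moreover $\sum_{\varpi\leq x}f(\varpi)/\varpi=\log\log x+O(1)$. Apply Theorem \ref{shiu} with $y=4J$ and $\beta=\delta/4$.
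\end{proof}

\end{document}
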